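\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\drop}{\operatorname{drop}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\mst}{\operatorname{mst}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}

\title{Universal Steiner Trees:\\ An $O(\log^3 n)$ Algorithm and a Super-Logarithmic Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A universal Steiner tree (UST) is one rooted spanning tree of a graph whose subtrees approximate the optimal Steiner tree of every terminal set containing the root. Busch et al.\ (FOCS 2023) proved that ratio $O(\log^7 n)$ is always achievable. The best lower bound has been $\Omega(\log n)$ since 2005.

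We improve both bounds. We give a randomized polynomial-time algorithm for $O(\log^3 n)$-approximate USTs in general graphs. In graphs of doubling dimension $d$ the ratio is $O(d^2\log^2 d\cdot\log n)$. We also prove that a logarithmic ratio is impossible: some complete graphs with Euclidean weights require ratio $\log^{3/2-o(1)} n$. The algorithm builds the tree directly, without a hierarchy of partitions. The lower bound shows that in any bounded-diameter partition of a $d$-dimensional ball, some short tree meets $\tilde\Omega(d^{3/2})$ clusters.
\end{abstract}

\section{Introduction}

Suppose that a server must fix its routes before it learns which clients it will serve. If the routes form a tree, every vertex needs to store only one parent. Once the clients are known, the server pays for the edges on their routes, and would like to pay little more than for a Steiner tree designed for those clients. Jia et al.~\cite{JLNRS} formalized this goal.

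\begin{definition}[Universal Steiner Tree]
Let $G=(V,E,w)$ be a weighted graph with root $r$. For $r\in S\subseteq V$, let $\OPT_S$ be the least weight of a subtree of $G$ containing $S$. For a spanning tree $T\subseteq G$, let $T\{S\}$ be the union of the paths in $T$ from $S$ to $r$. Then $T$ is a \emph{$\rho$-approximate UST} if $w(T\{S\})\le\rho\cdot\OPT_S$ for all such $S$.
\end{definition}

For general $n$-vertex graphs, Busch, Dutta, Radhakrishnan, Rajaraman and Srinivasagopalan~\cite{BDRRS} obtained $\rho=2^{O(\sqrt{\log n})}$. Busch, Chen, Filtser, Hathcock, Hershkowitz and Rajaraman~\cite{BCFHHR} then obtained $O(\log^7 n)$, which to our knowledge is the best previous bound. For complete graphs with metric weights, $O(\log^2 n)$ is known~\cite{GHR}. In both settings the best lower bound was $\Omega(\log n)$~\cite{JLNRS}. Narrowing this gap is the first open problem of~\cite{BCFHHR}.

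\begin{quote}\emph{We show that the optimal ratio for general graphs lies between $\log^{3/2-o(1)}n$ and $O(\log^3 n)$.}\end{quote}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|c|}
\hline
\textbf{Family} & \textbf{Previous} & \textbf{This paper} & \textbf{Thm.}\\ \hline
General graphs & $O(\log^7 n)$ \cite{BCFHHR} & $O(\log^3 n)$ & \ref{thm:gen}\\ \hline
Doubling graphs & $\tilde O(d^7)\cdot\log n$ \cite{BCFHHR} & $\tilde O(d^2)\cdot\log n$ & \ref{thm:dd}\\ \hline
Complete doubling graphs & $\tilde O(d^3)\cdot\log n$ \cite{Fil} & $\tilde O(d^2)\cdot\log n$ & \ref{thm:dd}\\ \hline
Lower bound, even for metrics & $\Omega(\log n)$ \cite{JLNRS} & $\log^{3/2-o(1)}n$ & \ref{thm:lb}\\ \hline
\end{tabular}
\caption{Approximation ratios for USTs. Here $\tilde O$ hides powers of $\log d$.}
\end{table}

\subsection{Improved USTs}

\begin{theorem}\label{thm:gen}
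Every connected weighted graph has, for every root, an $O(\log^3 n)$-approximate UST. A polynomial-time algorithm finds one with probability at least $1-1/n$.
\end{theorem}

This also improves the best bound we know for planar and minor-free graphs, which was the general one. The same algorithm does better in low dimension.

\begin{theorem}\label{thm:dd}
If the graph has doubling dimension at most $d$, where $d\ge2$, then the ratio in Theorem~\ref{thm:gen} can be taken to be $O(d^2\log^2 d\cdot\log n)$.
\end{theorem}

\subsection{A Super-Logarithmic Lower Bound}

The natural hope is that $O(\log n)$ is the right answer, as it is for probabilistic tree embeddings. It is not.

\begin{theorem}\label{thm:lb}
For every large $n$ there is a rooted complete graph on $n$ points with Euclidean weights in which every UST has ratio
\[
\Omega\!\left(\frac{\log^{3/2}n}{(\log\log n)^{9/2}}\right).
\]
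\end{theorem}

We do not determine the optimal exponent. In particular, our upper bound for general graphs remains a factor of $\log n$ above the bound of~\cite{GHR} for complete graphs.

\subsection{Additional Related Work}

\paragraph*{Tree Embeddings.} Every metric embeds into a random tree with expected stretch $O(\log n)$~\cite{FRT}, and Hajiaghayi~\cite{Haj} recently achieved this with spanning trees. Such a tree is $O(\log n)$-approximate in expectation for each fixed $S$, which is optimal~\cite{BCK}. Theorem~\ref{thm:lb} shows that serving all $S$ at once is strictly harder. Building a spanning tree around long protected paths, or highways, is an idea from the work on low-stretch trees~\cite{ABN,AN,Haj}.

\paragraph*{Sparse Partitions.} The bounds of~\cite{JLNRS,BDRRS,BCFHHR,Fil} use partitions in which each small ball meets few clusters. Filtser~\cite{Fil} obtained these from the random start times of Miller, Peng and Xu~\cite{MPX}, by showing that few centers come close to winning any vertex. The dangling nets of~\cite{BCFHHR} express this as an additive guarantee. Lemma~\ref{lem:moment} is an analogue for highways. Its proof uses geometrically increasing sampling rates, in the manner of Thorup and Zwick~\cite{TZ}. That a good UST yields a good partition was observed in~\cite{BDRRS}.

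\paragraph*{Volume Arguments.} Our lower bound extends the proof of Lebesgue's covering theorem through a partition of unity. Smoothing a map with an exponential kernel and then bounding its Jacobian is an idea of Gromov~\cite{Gro} and of Besson, Courtois and Gallot~\cite{BCG}.

\section{Overview of Challenges and Intuition}

\subsection{Building the Tree}

\paragraph*{Previous Approach.} The algorithm of~\cite{BCFHHR} builds nested partitions from the bottom up, with consecutive scales a factor $\log^2 n$ apart. It then applies the reduction of~\cite{BDRRS}, which loses a further $\log^5 n$. Refining partitions from the top down is problematic, because a small ball can break into many pieces that are far apart inside their cluster.

\paragraph*{Our Approach.} We work from the top down but never delete an edge. At scale $\delta$, the frozen part of the tree spreads through the graph at unit speed. In each of $L=O(\log n)$ rounds, spaced $\Theta(\delta)$ apart, random vertices freeze their current paths to the region already reached. These paths are the highways. The sampling rate doubles in each round. If many highways nearly tie in the race to a vertex, then one of their sources was likely to be sampled a round earlier, and would have won outright. So near-ties are rare.

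Finer scales reroute everything outside the highways. We show that a path is rerouted for a total length of only $O(L)$ times the next finer scale. Scales a factor $O(L)$ apart therefore do not interfere. One danger is that the end of a highway is rerouted back into the highway itself. We prevent this by letting each highway extend itself faster than its surroundings spread.

A set of cost $\OPT_S$ is covered by $O(\OPT_S/\delta)$ balls of radius $\delta$. Each highway that it uses costs $O(L^2\delta)$ before reaching a coarser highway. Finally, the number of near-ties at a vertex is $O(\log n)$ \emph{summed over all relevant scales}. This gives $O(L^2\log n)$.

\subsection{The Lower Bound}

A UST yields a partition in which short trees meet few clusters. Given such a partition of the unit ball in $\mathbb{R}^d$, we map each point to an average of nearby cluster representatives. This map is close to the identity, so its image has large volume. Where few clusters meet, its derivative has low rank. Where many clusters meet, nearby points must see overlapping families of clusters, since otherwise we could join their families into a short tree meeting too many. The overlap lets us smooth the map until its Jacobian is tiny, contradicting the volume bound.

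\section{Notation, Conventions and Preliminaries}

\paragraph*{Graphs.} Graphs are connected, with $n\ge2$ vertices and positive weights, the least of which is $w_{\min}$. We write $\dist$ for distance in $G$ and $\dist_T$ for distance in $T$. A \emph{$\delta$-net} is a maximal set of vertices at pairwise distance greater than $\delta$. We write $a_+=\max(a,0)$.

\paragraph*{Doubling Dimension.} A metric has doubling dimension at most $d$ if every ball is covered by $2^d$ balls of half its radius. In that case a ball of radius $R\ge\delta$ contains at most $(2R/\delta)^{O(d)}$ points of a $\delta$-net.

\paragraph*{Euclidean Space.} We write $|\cdot|$ for the Euclidean norm of a vector, $\B$ for the closed unit ball of $\mathbb{R}^d$, and $\mst(S)$ for the length of a minimum spanning tree of $S$. A matrix $M$ has singular values $s_1(M)\ge s_2(M)\ge\cdots$, operator norm $\|M\|=s_1(M)$ and nuclear norm $\|M\|_*=\sum_j s_j(M)$. We use three classical facts.
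\begin{itemize}
\item \textbf{Brouwer:} a continuous map $\B\to\B$ has a fixed point.
\item \textbf{Area formula:} a Lipschitz map $\Phi:\B\to\mathbb{R}^d$ satisfies $\operatorname{vol}\Phi(\B)\le\int_\B|\det D\Phi|$.
\item \textbf{Weyl:} if $R$ has rank at most $k$, then $s_{k+j}(M+R)\le s_j(M)$.
\end{itemize}

\section{USTs via Highways}\label{sec:upper}

Given an integer $L$, set
\[
\gamma=256L,\qquad \delta_j=\gamma^j\cdot\frac{w_{\min}}{14Ln},\qquad \Delta_j=7L\delta_j .
\]
Let $J$ be least with $\delta_J\ge w(G)$, and let $N_j$ be a $\delta_j$-net for each $j<J$. For every $i$,
\begin{equation}\label{eq:sep}
\sum_{j<i}16^{i-j}\Delta_j\le 7L\delta_i\cdot\frac{32}{\gamma}\le\delta_i .
\end{equation}
Call $L$ \emph{admissible} if $2\le L\le n$ and, for all $j<J$, every ball of radius $2\Delta_{j+1}$ contains at most $2^L$ points of $N_j$. This section proves the following.

\begin{theorem}\label{thm:meta}
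For admissible $L$, a polynomial-time algorithm returns an $O(L^2\log n)$-approximate UST with probability at least $1-1/n$.
\end{theorem}

\subsection{The Algorithm}

Each $v\ne r$ has a pointer $p(v)$ to a neighbor. We maintain disjoint paths called \emph{highways}, each of which follows the pointers and has a \emph{level}. The algorithm runs stages $J,J-1,\dots,0$. Stage $j$ produces a \emph{clock} $\tau_j:V\to\mathbb{R}_{\ge0}$. The \emph{frozen set} $F_j$ consists of $r$ and all vertices on highways at the end of stage $j$. The pointer of a frozen vertex never changes again.

Stage $J$ takes $p$ from a shortest-path tree rooted at $r$, and sets $\tau_J=\dist(\cdot,r)$ and $F_J=\{r\}$.

Write $\drop_t(u)=(\tau_t(u)-\tau_t(p(u)))_+$. For $u$ on a highway of level $i\ge j$, define its \emph{delay} in stage $j$ as
\[
\lambda_j(u)=\sum_{t=j+1}^{i}16^{j-t}\drop_t(u).
\]
This depends only on earlier stages, and it is zero when $i=j$.

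Stage $j<J$ \emph{claims} every vertex once, and $\tau_j(v)$ is the time at which $v$ is claimed. At time $0$ it claims $F_{j+1}$. It then processes the following events in order of time, breaking ties in a fixed way.
\begin{enumerate}
\item \textbf{Spread.} If $u$ has been claimed and a neighbor $v$ is unclaimed at time $\tau_j(u)+w(u,v)$, claim $v$ and set $p(v)=u$.
\item \textbf{Extend.} If $u$ is the last vertex of a highway of level greater than $j$, and $p(u)$ is unclaimed at time $\tau_j(u)+\lambda_j(u)$, claim $p(u)$ and append it to that highway.
\item \textbf{Round $k$,} for $k=1,\dots,L$. At time $6k\delta_j$, \emph{activate} each $y\in N_j$ independently with probability $\pi_k=2^{k-L}$. Handle the activated vertices in turn, with no other event in between. If $y$ is unclaimed, claim $y,p(y),p(p(y)),\dots$, stopping just before the first vertex that is already claimed. These vertices form a new highway of level $j$ and round $k$.
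\end{enumerate}
Only Spread changes pointers. The output $T$ consists of the edges $\{v,p(v)\}$ after stage $0$.

For rational weights, $J$ is polynomial in the input length. Each stage is a run of Dijkstra's algorithm with $O(nL)$ additional events, and all times have polynomially many bits. So the running time is polynomial.

\paragraph*{Basic Properties.} For $v\ne r$, the \emph{type} of $v$, and of the edge from $v$ to $p(v)$, is the least $t$ with $v\notin F_t$. Thus $v\in F_j$ exactly when $j<t$, and the final pointer of $v$ is set in stage $t$.
\begin{itemize}
\item[(P1)] Each $\tau_j$ is $1$-Lipschitz, vanishes at $r$, and is at most $\Delta_j$. The last bound holds because round $L$ activates all of $N_j$.
\item[(P2)] If $v\notin F_j$, then its pointer at the end of stage $j$ satisfies $\tau_j(p(v))=\tau_j(v)-w(v,p(v))$. In particular, an edge of type $t$ lowers $\tau_t$ by exactly its weight.
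\item[(P3)] If $v\in F_j\setminus\{r\}$, then $\tau_j(p(v))\le\tau_j(v)+\lambda_j(v)$. This is immediate from rules 2 and 3.
\end{itemize}
From now on, highways include all their extensions. Let $Q_i$ consist of $r$ and all vertices on highways of level at least $i$. Then $F_i\subseteq Q_i$ for $i\le J$, and $Q_J=Q_{J+1}=\{r\}$.

\subsection{Analysis of the Distance to a Highway}

We first bound how much the finer stages can reroute a path.

\begin{lemma}\label{lem:drift}
Let $0\le i\le J+1$. Consider a walk from $a$ to $b$ along the final pointers, all of whose vertices except possibly the last lie outside $Q_i$. Its edges of type less than $i$ have total weight at most
\[
3\sum_{j<i}4^{i-1-j}\big(\tau_j(a)-\tau_j(b)\big).
\]
\end{lemma}

\begin{proof}
Let $D_j^-$ and $D_j^+$ be the total decrease and total increase of $\tau_j$ over the edges of the walk. By (P2), the edges of type $t$ have total weight at most $D_t^-$.

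Fix $j<i$. An edge of type less than $j$ raises $\tau_j$ by at most its weight, and an edge of type $j$ lowers $\tau_j$. An edge of type greater than $j$ leaves a vertex $v\in F_j$, which lies on a highway of level less than $i$. By (P3) it raises $\tau_j$ by at most $\sum_{t=j+1}^{i-1}16^{j-t}\drop_t(v)$. Therefore
\[
D_j^-=\tau_j(a)-\tau_j(b)+D_j^+\le\tau_j(a)-\tau_j(b)+\sum_{t<j}D_t^-+\sum_{t=j+1}^{i-1}16^{j-t}D_t^- .
\]
Multiply by $4^{-j}$ and sum over $j<i$. Put $Z=\sum_{j<i}4^{-j}D_j^-$. Each of the last two sums contributes at most $Z\sum_{m\ge1}4^{-m}=Z/3$. Hence $Z\le3\sum_{j<i}4^{-j}(\tau_j(a)-\tau_j(b))$. The weight in question is at most $\sum_{j<i}D_j^-\le4^{i-1}Z$.
\end{proof}

Applied with $i=J+1$, the lemma says that a cycle of pointers would have weight at most zero. So \emph{$T$ is a spanning tree}. Let $q_i(x)$ be the first vertex of $Q_i$ on the path in $T$ from $x$ to $r$.

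\begin{lemma}\label{lem:path}
For all $x$ and $i\le J$, we have $\dist_T(x,q_i(x))+\tau_i(q_i(x))\le\tau_i(x)+\delta_i$.
\end{lemma}

\begin{proof}
The path from $x$ to $q=q_i(x)$ has no edge of type greater than $i$, because $F_i\subseteq Q_i$. Let $\ell$ be the weight of its edges of type $i$, and $\ell'$ the weight of the others. Lemma~\ref{lem:drift}, (P1) and \eqref{eq:sep} give $\ell'\le\delta_i/2$. By (P1) and (P2), $\tau_i(q)\le\tau_i(x)-\ell+\ell'$. So $\ell+\ell'+\tau_i(q)\le\tau_i(x)+2\ell'\le\tau_i(x)+\delta_i$.
\end{proof}

Next we show that extensions do not carry a highway far. Let $\core(H)$ consist of the vertices that the highway $H$ had when it was created, together with the vertex to which the last of them points.

\begin{lemma}\label{lem:tail}
If $H$ has level $i$ and round $k$, then every $q\in H$ satisfies
\[
6k\delta_i+\dist(q,\core(H))\le\tau_i(q)+2\delta_i .
\]
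\end{lemma}

\begin{proof}
The original vertices of $H$ lie in the core and have $\tau_i=6k\delta_i$. Let $z_0$ be the last of them. Suppose $z_1,z_2,\dots$ were appended later, with $z_a$ appended in stage $j_a<i$ after delay $\mu_a=\lambda_{j_a}(z_{a-1})$. The delays within stage $j$ add up to a value of $\tau_j$, so their sum is at most $\Delta_j$. By \eqref{eq:sep},
\[
\sum_a16^{i-j_a}\mu_a\le\delta_i .
\]
The first term is at least $\drop_i(z_0)=6k\delta_i-\tau_i(z_1)\ge0$. For $a\ge2$, the vertex $z_{a-1}$ has type $t=j_{a-1}+1$, and $j_a<t\le i$. By (P2), $\drop_t(z_{a-1})=w(z_{a-1},z_a)$, so the $a$th term is at least this weight. Hence each appended vertex $q$ satisfies
\[
6k\delta_i-\tau_i(z_1)+\dist(z_1,q)\le\delta_i .
\]
In particular $\dist(z_1,q)\le\delta_i$, so $\tau_i(z_1)\le\tau_i(q)+\delta_i$. Since $z_1\in\core(H)$, the lemma follows.
\end{proof}

\begin{definition}[Near Highways]
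A highway $H$ of level $i$ and round $k$ is \emph{near} a vertex $b$ if $6k\delta_i+\dist(b,\core(H))\le\tau_i(b)+5\delta_i$. Let $m_i(b)$ be the number of highways of level $i$ near $b$.
\end{definition}

\begin{lemma}\label{lem:near}
Let $x\in V$ and $i\le J$.
\begin{enumerate}
\item If $q_i(x)$ lies on a highway $H$ of level $i$, then $H$ is near every $b$ with $\dist(b,x)\le\delta_i$.
\item If $\dist(x,r)\le\delta_i$, then $q_i(x)=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $q=q_i(x)$. For the first claim, let $k$ be the round of $H$. Lemmas~\ref{lem:tail} and~\ref{lem:path} give
\[
6k\delta_i+\dist(b,\core(H))\le\tau_i(q)+2\delta_i+\dist(q,x)+\delta_i\le\tau_i(x)+4\delta_i\le\tau_i(b)+5\delta_i .
\]
For the second, $\tau_i(x)\le\delta_i$, so Lemma~\ref{lem:path} gives $\dist(q,r)\le3\delta_i$. If $q$ lay on a highway of level $i'\ge i$, Lemma~\ref{lem:tail} would give $\dist(q,r)\ge\tau_{i'}(q)\ge4\delta_{i'}$, a contradiction.
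\end{proof}

\subsection{Analysis of the Number of Near Highways}

\begin{lemma}\label{lem:moment}
Let $L$ be admissible, $i<J$ and $b\in V$. Conditioned on any outcome of the stages above $i$, we have $\E\big[(3/2)^{m_i(b)}\big]\le24L$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_i$. For $y\in N_i$, follow the pointers from $y$ as they were at the start of stage $i$. Let $P_k(y)$ be this path up to and including the first vertex claimed before round $k$ begins. Put
\[
a_k(y)=6k\delta+\dist(b,P_k(y)).
\]
This is determined before round $k$. Since $P_{k+1}(y)\subseteq P_k(y)$, we have $a_{k+1}(y)\ge a_k(y)+6\delta$.

Let $\mathcal A_k$ be the set activated in round $k$, and let $y\in\mathcal A_k$. When the round ends, $y$ is claimed, and every vertex claimed during the round points to a claimed vertex. So all of $P_k(y)$ is claimed, and $\tau_i(b)\le a_k(y)$. Moreover, if $y$ creates a highway in this round, its core lies in $P_k(y)$.

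Fix an integer $h\in[0,7L]$, and let $\mathcal E_h$ be the event $h\delta\le\tau_i(b)<(h+1)\delta$. Define
\[
\mathcal U_k=\{y\in N_i:a_k(y)<h\delta\},\qquad \mathcal W_k=\{y\in N_i:a_k(y)<(h+6)\delta\}.
\]
Then $\mathcal W_{k+1}\subseteq\mathcal U_k$. On $\mathcal E_h$, the previous paragraph shows that $\mathcal U_k\cap\mathcal A_k=\emptyset$ for all $k$, and that $m_i(b)\le\sum_k|\mathcal W_k\cap\mathcal A_k|$. Set
\[
\xi_k=\mathbf 1[\mathcal U_k\cap\mathcal A_k=\emptyset]\cdot(3/2)^{|\mathcal W_k\cap\mathcal A_k|}\cdot\exp\!\big(\pi_k|\mathcal U_k|-\tfrac12\pi_k|\mathcal W_k|\big).
\]
Given the history before round $k$, the product of the first two factors has expectation at most $(1-\pi_k)^{|\mathcal U_k|}(1+\pi_k/2)^{|\mathcal W_k|}$. So $\xi_k$ has conditional expectation at most $1$, and $\E\prod_k\xi_k\le1$.

Since $\frac12\pi_{k+1}|\mathcal W_{k+1}|\le\pi_k|\mathcal U_k|$, the exponents sum to at least $-\frac12\pi_1|\mathcal W_1|=-2^{-L}|\mathcal W_1|$. All vertices of $P_1(y)$ except the last lie outside $F_{i+1}$, so by (P1) and (P2) this path has length at most $\Delta_{i+1}$. Hence $\mathcal W_1$ lies within distance $\Delta_i+\Delta_{i+1}$ of $b$, and admissibility gives $|\mathcal W_1|\le2^L$. Therefore
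\[
\mathbf 1[\mathcal E_h]\cdot(3/2)^{m_i(b)}\le e\prod_k\xi_k .
\]
Taking expectations and summing over $h$ gives the bound $e(7L+1)\le24L$.
\end{proof}

\subsection{The Global Argument}

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
For $x\ne r$, let $i_0$ be the largest level with $2\Delta_{i_0}\le\dist(x,r)/n$. It exists because $2\Delta_0=w_{\min}/n$. Let $i_1\le J$ be the least level with $\delta_{i_1}\ge\dist(x,r)$, and put $I(x)=\{i_0,\dots,i_1-1\}$. From $\delta_{i_1-1}<\dist(x,r)<2n\Delta_{i_0+1}$ we get $\gamma^{|I(x)|}\le\gamma^3n\le2^{24}n^4$.

As $24L\le\gamma$, applying Lemma~\ref{lem:moment} stage by stage gives
\[
\E\big[(3/2)^{\sum_{i\in I(x)}m_i(b)}\big]\le2^{24}n^4 .
\]
By Markov's inequality and a union bound, with probability at least $1-1/n$,
\begin{equation}\label{eq:good}
\sum_{i\in I(x)}m_i(b)=O(\log n)\qquad\text{for all $b\in V$ and $x\ne r$.}
\end{equation}

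Assume \eqref{eq:good}. Let $S\ne\{r\}$ contain $r$, and let $x$ be a vertex of $S$ farthest from $r$. By Lemma~\ref{lem:near}, $q_{i_1}(y)=r$ for all $y\in S$. So the path from $y$ to $r$ consists of an initial part ending at $q_{i_0}(y)$, followed by one segment from $q_i(y)$ to $q_{i+1}(y)$ for each $i\in I(x)$. By Lemma~\ref{lem:path}, the initial parts have total weight at most $2n\Delta_{i_0}\le\OPT_S$.

Fix $i\in I(x)$. The $i$th segment of $y$ is empty unless $q_i(y)$ lies on a highway of level exactly $i$. Let $\mathcal H_i$ be the set of highways that arise in this way from $S$. Among the terminals with $q_i(y)$ on a given $H\in\mathcal H_i$, take one that enters $H$ earliest. Its segment contains the segments of the others, and has length at most $2\Delta_{i+1}$ by Lemma~\ref{lem:path}. Thus
\[
w(T\{S\})\le\OPT_S+\sum_{i\in I(x)}2\Delta_{i+1}|\mathcal H_i| .
\]

Traverse an optimal Steiner tree by a closed walk of length $2\OPT_S$, parametrized cyclically by length. Let $b(s)$ be the vertex most recently visited at position $s$. After a visit to $y\in S$, we have $\dist(b(s),y)\le\delta_i$ for an interval of positions of length $\delta_i<\OPT_S$. By Lemma~\ref{lem:near}, each $H\in\mathcal H_i$ is therefore near $b(s)$ throughout such an interval. Hence $\delta_i|\mathcal H_i|\le\int m_i(b(s))\,ds$. Since $\Delta_{i+1}=7L\gamma\delta_i$,
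\[
w(T\{S\})\le\OPT_S+14L\gamma\int\sum_{i\in I(x)}m_i(b(s))\,ds=O(L^2\log n)\cdot\OPT_S .\qedhere
\]
\end{proof}

\section{Short Trees Meeting Many Clusters}\label{sec:lower}

This section proves the geometric statement behind the lower bound. Its notation is independent of Section~\ref{sec:upper}.

\begin{theorem}\label{thm:partition}
Let $d$ be large and $\varepsilon=d^{-2}$. Let $X\subset\B$ have at most $d^{4d}$ points, with every point of $\B$ within $\varepsilon$ of $X$. For every partition of $X$ into clusters of diameter at most $1/10$, some $S\subseteq X$ with $\mst(S)\le1/10$ meets $\Omega(d^{3/2}/\log^3d)$ clusters.
\end{theorem}

Set
\[
c=10^7,\quad s=\frac{c\ln^2d}{\sqrt d},\quad k=\Big\lceil\frac d{\ln d}\Big\rceil,\quad \eta=\frac1{\ln d},\quad \ell_i=(2^{i+1}-1)s,\quad k_i=(2-\eta)^ik .
\]
Let $m$ be largest with $\ell_m\le1/10$. For large $d$ we have $1\le m\le\ln d$ and $2^m\ge1/(40s)$. So
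\[
k_m\ge2^mk(1-m\eta/2)\ge k/(80s)=\Omega(d^{3/2}/\log^3d).
\]
Call $y\in X$ \emph{$i$-rich} if some $S\subseteq X$ containing $y$ has $\mst(S)\le\ell_i$ and meets at least $k_i$ clusters. It suffices to find an $m$-rich point. \emph{We assume for the rest of the section that there is none.}

\subsection{Nearby Rich Points Share Clusters}

Let $Y$ be the set of $0$-rich points. The \emph{grade} of $y\in Y$ is the largest $i<m$ for which $y$ is $i$-rich. Fix a set $S_y$ witnessing this, and a family $\sigma(y)$ of exactly $\lceil k_i\rceil$ clusters that it meets. Let $u(y)$ be the indicator vector of $\sigma(y)$, scaled to have Euclidean norm $1$. Its coordinates $u_C(y)\ge0$ are indexed by clusters.

\begin{lemma}\label{lem:overlap}
If $y,y'\in Y$ have the same grade and $|y-y'|\le s$, then $\langle u(y),u(y')\rangle\ge\eta$.
\end{lemma}

\begin{proof}
Let $i$ be the grade. Then $\mst(S_y\cup S_{y'})\le2\ell_i+s=\ell_{i+1}$. Since $y$ is not $(i+1)$-rich, $|\sigma(y)\cup\sigma(y')|<(2-\eta)\lceil k_i\rceil$. Hence $|\sigma(y)\cap\sigma(y')|\ge\eta\lceil k_i\rceil$.
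\end{proof}

\subsection{Two Maps Close to the Identity}

Fix a point $z_C$ in each cluster $C$. The first map is for use away from $Y$. For $x\in\B$, let
\[
\omega_C(x)=(2\varepsilon-\dist(x,C))_+,\qquad \Phi_0(x)=\frac{\sum_C\omega_C(x)\,z_C}{\sum_C\omega_C(x)} .
\]
The denominator is at least $\varepsilon$, so $\Phi_0$ is Lipschitz.

\begin{lemma}\label{lem:rough}
Everywhere on $\B$, $|\Phi_0(x)-x|\le1/2$. At almost every $x$ with $\dist(x,Y)>2\varepsilon$, the derivative $D\Phi_0$ has rank less than $k$ and norm at most $2d^3$.
\end{lemma}

\begin{proof}
If $\omega_C(x)>0$, then $|z_C-x|\le1/10+2\varepsilon$. This gives the first claim.

Suppose $k$ clusters are within $2\varepsilon$ of $x$. Their points nearest to $x$ form a set with $\mst\le4\varepsilon k\le s$, so these points are $0$-rich and $\dist(x,Y)\le2\varepsilon$. Thus if $\dist(x,Y)>2\varepsilon$, fewer than $k$ of the $\omega_C$ are nonzero near $x$. Then
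\[
D\Phi_0=\frac{\sum_C(z_C-\Phi_0)(\nabla\omega_C)^{\top}}{\sum_C\omega_C}
\]
is a sum of fewer than $k$ matrices, each of rank at most one and norm at most $2/\varepsilon$.
\end{proof}

The second map is for use near $Y$, and is needed only if $Y\ne\emptyset$. Put $\beta=20d\ln d/s$. Let $\mu_x$ be the probability distribution on $Y$ with $\mu_x(y)\propto e^{-\beta|x-y|}$. Define
\[
\bar u(x)=\E_{y\sim\mu_x}u(y),\qquad \Phi_1(x)=\frac{\sum_C\bar u_C(x)^2\,z_C}{|\bar u(x)|^2}.
\]
The vector $\bar u$ is Lipschitz and never zero on the compact set $\B$, so $\Phi_1$ is Lipschitz.

\begin{lemma}\label{lem:smooth}
If $\dist(x,Y)\le3\varepsilon$, then $|\Phi_1(x)-x|\le1/2$. For almost every such $x$ there is a symmetric matrix $A\succeq I$ with $\det A\le2^{d/2}$ and $\|D\Phi_1(x)A^{-1}\|_*\le160d/c$.
\end{lemma}

\begin{proof}
Call $y\in Y$ \emph{close} if $|x-y|\le s/2$. The points that are not close have total $\mu_x$-mass at most
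\[
|X|\,e^{-\beta(s/2-3\varepsilon)}\le d^{4d}e^{-\beta s/4}=d^{-d}.
\]
Draw $y,y'$ independently from $\mu_x$. There are $m$ grades, so by Cauchy--Schwarz both points are close and have the same grade with probability at least $1/(4m)$. All inner products are nonnegative, so Lemma~\ref{lem:overlap} gives
\begin{equation}\label{eq:norm}
|\bar u|^2=\E\langle u(y),u(y')\rangle\ge\frac{\eta}{4m}\ge\frac1{4\ln^2d}.
\end{equation}

If $y$ is close and $C\in\sigma(y)$, then $|z_C-x|\le1/10+\ell_m+s/2\le1/4$. Clusters with $|z_C-x|>1/4$ therefore receive weight only from points that are not close, and the sum of $\bar u_C^2$ over them is at most $d^{-2d}$. Hence $|\Phi_1(x)-x|\le1/4+8d^{-2d}\ln^2d\le1/2$.

Now let $x\notin Y$, and put $g(y)=-\beta(x-y)/|x-y|$. With expectations over $\mu_x$, differentiation gives $\nabla\bar u_C=\E[u_C\,(g-\E g)]$. Define
\[
A=\Big(I+\frac d{\beta^2}\E[gg^\top]\Big)^{1/2}.
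\]
Since $|g|=\beta$, the trace of $A^2$ is $2d$. The AM--GM inequality gives $\det A\le2^{d/2}$. Also $\E[gg^\top]\preceq(\beta^2/d)A^2$, so for every unit vector $v$,
\[
\langle v,A^{-1}\nabla\bar u_C\rangle\le\sqrt{\E u_C^2}\,\sqrt{\E\langle A^{-1}v,g\rangle^2}\le\frac\beta{\sqrt d}\sqrt{\E u_C^2}.
\]
This bounds $|A^{-1}\nabla\bar u_C|$. We have
\[
D\Phi_1A^{-1}=\frac2{|\bar u|^2}\sum_C\bar u_C\,(z_C-\Phi_1)(A^{-1}\nabla\bar u_C)^\top .
\]
Using $|z_C-\Phi_1|\le2$, then Cauchy--Schwarz with $\sum_C\E u_C^2=1$, and then \eqref{eq:norm},
\[
\|D\Phi_1A^{-1}\|_*\le\frac{4\beta}{\sqrt d\,|\bar u|^2}\sum_C\bar u_C\sqrt{\E u_C^2}\le\frac{4\beta}{\sqrt d\,|\bar u|}\le\frac{8\beta\ln d}{\sqrt d}=\frac{160d}c .\qedhere
\]
\end{proof}

\subsection{The Volume Argument}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Let $\theta(x)=\min\{1,(3-\dist(x,Y)/\varepsilon)_+\}$ and $\Phi=\theta\Phi_1+(1-\theta)\Phi_0$. If $Y$ is empty, take $\Phi=\Phi_0$. The map $\Phi$ is Lipschitz, and $|\Phi(x)-x|\le1/2$ on $\B$. For $|z|\le1/2$, the map $x\mapsto z+x-\Phi(x)$ sends $\B$ to itself, and a fixed point satisfies $\Phi(x)=z$. Hence $\operatorname{vol}\Phi(\B)\ge2^{-d}\operatorname{vol}\B$. We contradict the area formula by showing that $|\det D\Phi|<2^{-d}$ almost everywhere.

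Where $\dist(x,Y)>3\varepsilon$, we have $\Phi=\Phi_0$, and the determinant vanishes by Lemma~\ref{lem:rough}. At almost every other point,
\[
D\Phi=\theta D\Phi_1+R,\qquad R=(1-\theta)D\Phi_0+(\Phi_1-\Phi_0)(\nabla\theta)^\top .
\]
If $\dist(x,Y)<2\varepsilon$, then $R=0$. The set where $\dist(x,Y)=2\varepsilon$ has measure zero. Otherwise Lemma~\ref{lem:rough} and $|\nabla\theta|\le d^2$ show that $R$ has rank at most $k$ and norm at most $4d^3$.

Take $A$ from Lemma~\ref{lem:smooth}, and put $M=D\Phi\,A^{-1}=\theta D\Phi_1A^{-1}+RA^{-1}$. The $k$ largest singular values of $M$ are each at most $5d^3$, and $(5d^3)^k\le e^{4d}$ for large $d$. By Weyl's inequality, the other $d-k\ge d/2$ singular values sum to at most $160d/c$. By AM--GM their product is at most $(320/c)^{d/2}$. Therefore
\[
|\det D\Phi|=|\det M|\det A\le\big(e^4\sqrt{640/c}\,\big)^d<2^{-d}.\qedhere
\]
\end{proof}

\section{Deriving the UST Bounds}

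\subsection{USTs in General and Doubling Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
The value $L=\max\{2,\lceil\log_2n\rceil\}$ is admissible because $|N_j|\le n$. Apply Theorem~\ref{thm:meta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dd}]
We have $2\Delta_{j+1}/\delta_j=O(L^2)$, so a ball of radius $2\Delta_{j+1}$ contains at most $L^{O(d)}$ points of $N_j$. This is at most $2^L$ for some $L=O(d\log d)$. Apply Theorem~\ref{thm:meta} with the smaller of this value and the previous one.
\end{proof}

\subsection{The Lower Bound for USTs}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $d$ be largest with $d^{3d}\le n$. Then $d=\Theta(\log n/\log\log n)$, and $n\le d^{4d}$ for large $n$. A maximal $d^{-2}$-separated subset of $\B$ containing the origin has at most $(3d^2)^d\le n$ points. Add arbitrary points of $\B$ to obtain a set $X$ of size $n$. Root the complete Euclidean graph on $X$ at the origin $r$, and let $T$ be a $\rho$-approximate UST.

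View the edges of $T$ as segments, and put $D=1/40$. The vertices of depth less than $D$ form one cluster. A vertex with depth in $[iD,(i+1)D)$, where $i\ge1$, is \emph{anchored} at the point of depth $(i-1)D$ on its path to $r$. Vertices with the same anchor form a cluster. Every cluster has diameter at most $4D=1/10$ in $T$, and hence in $\mathbb{R}^d$.

Let $S$ be the set given by Theorem~\ref{thm:partition}, and suppose it meets $K$ clusters. For each anchored cluster that $S$ meets, $T\{S\cup\{r\}\}$ contains a path of length $D$ descending from the anchor. These paths have disjoint interiors, since distinct anchors either have the same depth or differ in depth by at least $D$. Therefore
\[
(K-1)D\le w(T\{S\cup\{r\}\})\le\rho\,(1+\mst(S))\le1.1\rho .
\]
So $\rho=\Omega(d^{3/2}/\log^3d)=\Omega(\log^{3/2}n/(\log\log n)^{9/2})$.
\end{proof}

\section{Conclusion and Future Directions}

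The optimal UST ratio is now known to be at least $\log^{3/2-o(1)}n$ and at most $O(\log^3n)$. We leave three questions.
\begin{enumerate}
\item \textbf{Matching Complete Graphs.} Does every graph have an $O(\log^2n)$-approximate UST? Our extra logarithm is the ratio $\gamma$ between scales. Our analysis needs it because one stage can reroute a path by $\Theta(L\delta_j)$, while the stage above tolerates only $O(\delta_{j+1})$.
\item \textbf{The Exponent for Metrics.} For complete graphs with metric weights, the exponent lies between $3/2$ and $2$. Can a non-Euclidean space force $2$?
\item \textbf{Restricted Graph Families.} Do planar graphs, or graphs of constant treewidth, have $O(\log n)$-approximate USTs?
\end{enumerate}

\end{document}
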